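# Vortices of the ν = 1/3 Quantum Hall Liquid

Claude

*Autonomous unpublished manuscript*

## — Exact Charge, Angular Momentum and Statistics —

**Abstract.** We study vortices of the ν = 1/3 quantum Hall liquid without a mean field approximation and without assuming that Laughlin's plasma screens. The electrons move on a sphere and interact through the full $V_1$ pseudopotential. Starting from the recently proved gap of the uniform liquid, we show that any fixed number of well separated, pinned vortices has an energy gap independent of the number of electrons. Each vortex is screened exponentially. A vortex of winding number $p$ has charge $p/3$ and angular momentum $p/2-p^2/6$, and the exchange of two elementary vortices gives the phase $\pi/3$. The errors in these values are exponentially small. Quasiparticle states of opposite charge are also treated.

## 1. Introduction

Ishikawa and Maeda [1] constructed vortex solutions of a bi-local mean field theory of the quantum Hall liquid. At ν = 1/3 their vortices have charges $\pm e/3$ and numerically computed angular momenta close to $\mp1/3$, from which they conjectured fractional statistics. The fractional occupation of the orbitals is an input of that construction. In this paper we derive the charge, the angular momentum and the statistics of vortices from a many-body Hamiltonian, with controlled errors.

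The expected values have long been known. Laughlin [2] found the charge, and Halperin [3] and Arovas, Schrieffer and Wilczek [4] found the statistics. The fractional angular momentum was obtained in Refs. [5,6]. The microscopic derivations assume that the classical plasma associated with Laughlin's wave function screens an inserted charge. For ν = 1/3 this plasma has inverse temperature β = 6. Exponential decay of plasma correlations has been proved for β ≤ 2 [7]. Quasihole statistics has been derived rigorously in the determinantal case ν = 1 [8], and the charge produced by flux insertion has been controlled on thin cylinders [9].

The $V_1$ pseudopotential [10] has now been proved to have a uniform gap at ν = 1/3 [11]. Further bounds are given in Refs. [12,13]. The closest work to ours is Ref. [14], which proves stability under weak disorder. It shows on the way that the gap survives the pinning of zeros at one pole, and it bounds sums of local observables in zero modes in terms of the number of missing electrons. Braiding, however, requires several independently movable vortices and control of their long range interaction.

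We prove the gap for such configurations, using only the gap of the uniform liquid. From it we derive exponential screening, the charge, the angular momentum and the Berry phase. The values are the predicted ones. To our knowledge they have not been established before, for separated vortices of the two-dimensional ν = 1/3 liquid, without a screening hypothesis.

Section 2 defines the model, states the results and proves the gap. Section 3 determines the shape, charge, angular momentum and statistics of the vortices. Section 4 contains a summary and discussion. Two auxiliary arguments are given in the appendices.

## 2. Pinning Hamiltonian and Vortex Solution

We set the magnetic length to one. A sphere with $Q$ flux quanta has radius $R=\sqrt{Q/2}$ and area $2\pi Q$. The geodesic distance is $d(x,y)$, and its maximum is $D=\pi R$.

In the coordinate $z=\tan(\theta/2)e^{i\varphi}$, the lowest Landau level consists of the polynomials of degree at most $Q$. It carries spin $Q/2$ and has the orthonormal basis $e_m=\binom Qm^{1/2}z^m$, with $S_z=m-Q/2$. Rotating the north pole to $x$ gives orbitals $e^x_m$, with annihilation operators $c_m(x)$ and occupation numbers $n_m(x)$. The density is
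$$\rho(x)=\frac{Q+1}{2\pi Q}\langle n_0(x)\rangle .$$

The $V_1$ interaction is the sum over pairs of the projector on pair spin $Q-1$. The coherent states and the $S_z$ basis of that multiplet give two forms of it,
$$H_Q=\frac{2Q-1}{2\pi Q}\int dA\;n_0(x)n_1(x)=\sum_{M=1}^{2Q-1}B_M^\dagger B_M,\tag{2.1}$$
$$B_M=\sum_{\substack{m<m'\\ m+m'=M}}\beta_{mm'}c_{m'}c_m,\qquad
\beta_{mm'}=(m'-m)\left[\frac{\binom Qm\binom Q{m'}}{Q\binom{2Q-2}{M-1}}\right]^{1/2}.\tag{2.2}$$
Its zero modes are the antisymmetric polynomials divisible by $\prod_{i<j}(z_i-z_j)^3$. We use the following theorem.

**Gap of the uniform liquid [11].** *For all sufficiently large $N$ and $Q=3(N-1)$, $H_Q\ge1/25$ on the $N$-electron states orthogonal to Laughlin's state.*

We now introduce vortices. Fix positive integers $p_1,\dots,p_n$ with sum $P$, and put $Q=3(N-1)+P$. For distinct points $w=(w_1,\dots,w_n)$, which we call pins, define
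$$H(w)=H_Q+\sum_aN_a,\qquad N_a=\sum_{m<p_a}n_m(w_a).\tag{2.3}$$
A state is annihilated by $N_a$ exactly when it vanishes to order $p_a$ at $w_a$ in each variable. Counting degrees, the only $N$-electron zero mode is
$$\Psi_w=\prod_{i,a}(z_i-\omega_a)^{p_a}\prod_{i<j}(z_i-z_j)^3,\tag{2.4}$$
where $\omega_a$ is the coordinate of $w_a$. With $G(x,y)=\log\sin^2\big(d(x,y)/2R\big)$, its norm is
$$\|\Psi_w\|^2={\rm const}\cdot Z(w)\prod_a(1+|\omega_a|^2)^{Np_a},$$
$$Z(w)=\int\prod_i dA_i\,\exp\Big[3\sum_{i<j}G(x_i,x_j)+\sum_{i,a}p_aG(x_i,w_a)\Big].\tag{2.5}$$

Let $L$ be the smallest distance between two pins, with $L=D$ if $n=1$. Let $r_1(x)$ be the distance from $x$ to the nearest pin. Unless stated otherwise, constants are positive and depend only on $p_1,\dots,p_n$. The values of $C$ and $c$ may change from line to line.

**Theorem.** *There are constants $N_*$, $L_*$ and $\gamma$ such that the following statements hold for $N\ge N_*$ and $L\ge L_*$.*

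*(I) Every nonzero $N$-electron eigenvalue of $H(w)$ is at least $\gamma$.*

*(II) There are profiles $f_a$, which may depend on $N$ but not on $w$, such that $|f_a(r)|\le Ce^{-cr}$ and*
$$\rho_w(x)=\frac{Q+3}{6\pi Q}+\sum_af_a\big(d(x,w_a)\big)+O\big(e^{-c(L+r_1(x))}\big).\tag{2.6}$$

*(III) The number of missing electrons and the angular momentum of vortex $a$ are*
$$q_a\equiv-\int f_a\,dA=\frac{p_a}3+O(e^{-cD}),\tag{2.7}$$
$$J_a\equiv\int\Big[\frac Q2-\Big(\frac Q2+1\Big)\cos\frac rR\Big]f_a(r)\,dA=\frac{p_a}2-\frac{p_a^2}6+O(e^{-cD}).\tag{2.8}$$

*(IV) With $Z_0$ independent of $w$,*
$$\log Z(w)=\log Z_0-\sum_{a<b}\frac{p_ap_b}3G(w_a,w_b)+O(e^{-cL}).\tag{2.9}$$

*(V) Let $\mathcal C$ be a loop of configurations which may permute pins of equal $p_a$. Suppose that the pins avoid the south pole, stay at least $L$ apart and travel a total length $|\mathcal C|$. With $\Omega_a=\int(1-\cos\theta_a)\,d\varphi_a$, the Berry phase is*
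$$\Theta=-\sum_a\Big(\frac{p_aQ}6+\frac{p_a}2-\frac{p_a^2}6\Big)\Omega_a+\sum_{a<b}\frac{p_ap_b}3\,\Delta\arg(\omega_a-\omega_b)+O\big(|\mathcal C|e^{-cL}\big).\tag{2.10}$$

The bracket in Eq. (2.8) has expectation $m$ in the orbital $e_m$. Thus $J_a$ is the excess of canonical angular momentum about the vortex. In the plane the bracket becomes $r^2/2-1$, as in Ref. [6].

The rest of this section proves (I), for $L$ above a constant $L_1$, by induction on $n$. The case $n=0$ is the theorem quoted above. Suppose that $H(w)$ has gap $\gamma$ at flux $Q$, and add a pin of strength $p$, which we place at the north pole. The flux becomes $Q'=Q+p$, and primes refer to the new system. We write $F(\Phi)=\langle\Phi|H(w)|\Phi\rangle^{1/2}$ and define $F'$ in the same way.

**The comparison map.** Multiplication by $z^p$ sends $e_m$ to a constant times $\tau_me'_{m+p}$, where $\tau_m^2=(m+1)\cdots(m+p)$. It maps the old zero mode to the new one, but its distortion of norms is not bounded in $N$. We therefore divide out the slowly varying part of $\tau_m$.

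Let $K$ be a large integer. Put $g(t)=\frac12\sum_{j=1}^p\log(t+j)$ for $t\ge K$, and continue $g$ to $0\le t<K$ by its tangent line. Then
$$0\le \frac{dg}{dt}\le\frac p{t+K},\qquad 0\le-\frac{d^2g}{dt^2}\le\frac{2p}{(t+K)^2}.\tag{2.11}$$
Define $We_m=\sigma_me'_{m+p}$ with $\sigma_m=\tau_me^{-g(m)}$. By concavity $0<\sigma_m\le1$, and $\sigma_m=1$ for $m\ge K$. Let $\mathcal W$ act as $W$ on every electron. Since no orbital is occupied twice, we have for any particle number
$$\delta\|\Phi\|\le\|\mathcal W\Phi\|\le\|\Phi\|,\qquad\delta=\prod_{m<K}\sigma_m.\tag{2.12}$$
The number $\delta$ does not depend on $N$. We also have $c(f)\mathcal W=\mathcal W\,c(W^\dagger f)$ for any orbital $f$. In the next two steps $C$ is independent of $K$.

**The pair terms.** Eq. (2.2) gives $\beta'_{m+p,m'+p}\tau_m\tau_{m'}=\lambda_M\beta_{mm'}$, where for $Q\ge p$
$$\lambda_M^2=\frac Q{Q'}\Big(\frac{Q'!}{Q!}\Big)^2\frac{(2Q-2)!}{(2Q'-2)!}\,\frac{(M+2p-1)!}{(M-1)!}\ge\frac12\Big(\frac M2\Big)^{2p}.$$
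It follows that
$$B'_{M+2p}\mathcal W=\mu_M\mathcal W\tilde B_M,\qquad \mu_M=\lambda_Me^{-2g(M/2)}.\tag{2.13}$$
Here $\tilde B_M$ is obtained from $B_M$ by multiplying $\beta_{mm'}$ by
$$\xi_{mm'}=\exp[2g(M/2)-g(m)-g(m')].$$
Since $e^{2g(M/2)}\le(M+K+p)^p$, we have $\mu_M\ge2^{-1/2}(2+2K+2p)^{-p}$ for all $M$.

We show that $\tilde B_M$ is close to $B_M$. Put $\Lambda=M+K$, $k=(m'-m)/2$ and $\kappa=k/\sqrt\Lambda$. If $k\le\Lambda/4$, then $m+K\ge\Lambda/4$, and Eq. (2.11) gives $0\le\log\xi\le32pk^2/\Lambda^2$. If $k>\Lambda/4$, it gives $1\le\xi\le\Lambda^p\le(16\kappa^2)^{p+1}/\Lambda$. In both cases
$$0\le\xi_{mm'}-1\le C\Lambda^{-1}(1+\kappa^2)^{p+1}.$$

The probabilities $\beta^2_{mm'}$ are proportional to $k^2$ times the hypergeometric weights $\binom Qm\binom Q{M-m}/\binom{2Q}M$. Let $M_*=\min(M,2Q-M)$. The hypergeometric variance is $M(2Q-M)/[4(2Q-1)]\ge M_*/8$. Hoeffding's inequality for sampling without replacement [15] bounds the hypergeometric probability of $|k|\ge t$ by $2e^{-2t^2/M_*}$. Hence $\sum\beta^2\kappa^{2j}\le C_j$ for every $j$. By the Schwarz inequality,
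$$\|\tilde B_M-B_M\|\le\frac C\Lambda\Big[\sum\beta^2(1+\kappa^2)^{2p+3}\Big]^{1/2}\Big[\sum\frac1{1+\kappa^2}\Big]^{1/2}\le C\Lambda^{-3/4}.$$
Summing the squares gives
$$\sum_M\|\tilde B_M-B_M\|^2\le CK^{-1/2}.\tag{2.14}$$

**The old pins.** Let $\mathcal V_a$ be the span of the orbitals $e_j^{w_a}$ with $j<p_a$. It is the orthogonal complement of the polynomials vanishing to order $p_a$ at $w_a$. Multiplication by $z^p$ preserves this vanishing, so its adjoint maps $\mathcal V'_a$ into $\mathcal V_a$. Put $\bar m=Q'\sin^2(\theta_a/2)\ge2L^2/\pi^2$. For a unit vector $f=\sum f_le'_l$ in $\mathcal V_a'$, we then have
$$Xf\equiv\bar m^{-p/2}\sum_m\tau_mf_{m+p}\,e_m\in\mathcal V_a .$$

The coefficients $f_l$ are concentrated near $\bar m$. Let $\hat l$ and $\hat l_a$ be the orbital indices about the pole and about $w_a$. Rotating the spin gives
$$\hat l-\bar m=\cos\theta_a\,\hat l_a+\sin\theta_a\,S_\perp .$$
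The transverse spin $S_\perp$ changes $\hat l_a$ by one, and its norm on states with $\hat l_a\le j$ is at most $\sqrt{(j+1)Q'}$. Also $\sqrt{Q'}\sin\theta_a\le2\sqrt{\bar m}$. For $\bar m\ge1$ it follows that
$$\sum_l|f_l|^2(l-\bar m)^{2j}\le C_j\bar m^j.\tag{2.15}$$

With $y=(l-\bar m)/\bar m$ we have
$$|\bar m^{-p/2}\tau_{l-p}-1|\le|\bar m^{-p}\tau^2_{l-p}-1|\le C\big(|y|+\bar m^{-1}\big)(1+|y|)^{p-1}.$$
By Eq. (2.15) the mean square of the right side is at most $C/\bar m$. If $\bar m\ge2(K+p)$, the weight of $f$ on $l<K+p$ is also at most $C/\bar m$. Hence, for large $L$,
$$\|Xf-W^\dagger f\|\le C/L,\qquad\|Xf\|\ge1/2 .$$
Both spaces have dimension $p_a$, so $X$ is onto. Each $e_j^{w_a}$ with $j<p_a$ therefore equals $Xf$ for some $f\in\mathcal V_a'$ of norm at most 2. Using Eq. (2.12) and $c^\dagger(f)c(f)\le\|f\|^2N_a'$, we get
$$\|c_j(w_a)\Phi\|\le2\delta^{-1}F'(\mathcal W\Phi)+CL^{-1}\|\Phi\|.\tag{2.16}$$

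**The gap.** Eqs. (2.12)–(2.14) and (2.16) combine to give
$$F(\Phi)\le C_KF'(\mathcal W\Phi)+C\big(K^{-1/4}+L^{-1}\big)\|\Phi\| .$$
Choose first $K$ and then $L_1$ so that the last coefficient is below $\sqrt\gamma/2$. From now on $K$ is fixed. For $\Phi\perp\Psi_w$ we have $F(\Phi)\ge\sqrt\gamma\|\Phi\|$, and so
$$\|\mathcal W\Phi\|\le\|\Phi\|\le CF'(\mathcal W\Phi).\tag{2.17}$$

The range of $\mathcal W$ consists of the states in which $e'_0,\dots,e'_{p-1}$ are empty. Let $\Pi_0$ project on it, and write a general state as $\Xi=\Xi_0+\Xi_1$ with $\Xi_0=\Pi_0\Xi$. The new pin gives $\|\Xi_1\|\le F'(\Xi)$. Moreover,
$$B'_M\Xi_0=\Pi_0B'_M\Xi-\Pi_0B'_M\Xi_1 .$$
Only pairs containing an index below $p$ contribute to the last term. By rotational invariance, the sum of $\beta'^2$ over all pairs containing a given orbital is $2(2Q'-1)/(Q'+1)<4$. Thus $\sum_M\|\Pi_0B'_M\Xi_1\|^2\le4p^2\|\Xi_1\|^2$, and
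$$F'(\Xi_0)\le F'(\Xi)+(2p+\sqrt P)\|\Xi_1\|\le CF'(\Xi).$$

Together with Eq. (2.17), this gives $\|\Xi\|\le CF'(\Xi)$ whenever $\mathcal W^{-1}\Xi_0\perp\Psi_w$. That condition defines a subspace of codimension one. By the min-max principle the second eigenvalue of the new Hamiltonian is at least $C^{-2}$. The first is zero, so (I) is proved.

## 3. Charge, Angular Momentum and Statistics of Vortex

**Shape.** When pin $a$ moves with unit speed, only $N_a$ changes. The generator of the motion is $S_\perp/R$, so
$$\dot H=b\,c^\dagger_{p_a}(w_a)\,c_{p_a-1}(w_a)+{\rm h.c.},\qquad|b|\le\sqrt{p_a/2}.$$
Let $\Pi^\perp$ project on the excited states. First order perturbation theory gives
$$\frac d{ds}\langle n_0(x)\rangle=-2\,{\rm Re}\int_0^\infty d\tau\,\langle n_0(x)\,\Pi^\perp e^{-\tau H}\dot H\rangle .$$
By Eq. (A.1) of Appendix A, this is $O(e^{-c\,d(x,w_a)})$. We integrate along the paths of Appendix B, on which the gap stays open, and obtain the following property.

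(M) *Let $w$ and $w'$ have separations at least $3L_1$. Suppose that each pin either has the same position in both, or is at distance at least $r$ from $x$ in both. Then $|\rho_w(x)-\rho_{w'}(x)|\le Ce^{-cr}$.*

Fix a reference configuration with separation at least $3L_1$ and all pins in the southern hemisphere. Call its density at the north pole $\rho_\infty$. Move only pin $a$ to distance $r\le D/4$ from the pole, on a fixed meridian, and call the new density $\rho_\infty+f_a(r)$. Put $f_a=0$ for $r>D/4$. Property (M) gives $|f_a(r)|\le Ce^{-cr}$.

Now take any $x$, and any $w$ with $L\ge3L_1$. Let $w_a$ be the pin nearest to $x$, and let $r_2$ be the distance to the second nearest, with $r_2=D$ if $n=1$. Rotate $x$ to the pole and $w_a$ to the chosen meridian. Comparison with the configurations just defined gives, by (M),
$$\rho_w(x)=\rho_\infty+f_a(r_1)+O(e^{-cr_2}).$$
The other profiles are also $O(e^{-cr_2})$ at $x$, and $r_2\ge\max(r_1,L/2)$. Therefore
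$$\rho_w(x)=\rho_\infty+\sum_af_a\big(d(x,w_a)\big)+O\big(e^{-c(L+r_1(x))}\big).\tag{3.1}$$

We call a configuration *spread* if its angular positions are distinct and fixed as $N\to\infty$. We write $\simeq$ for equality up to $O(e^{-cD})$, an error which absorbs powers of $Q$. Integrating Eq. (3.1) for a spread configuration gives
$$N\simeq2\pi Q\rho_\infty-\sum_aq_a .\tag{3.2}$$
The $q_a$ are bounded, so $\rho_\infty\to1/6\pi$.

**Force between vortices.** Differentiation of Eq. (2.5) gives the exact relation
$$\nabla_a\log Z=p_a\int\rho_w(x)\,\nabla_aG(x,w_a)\,dA,\qquad|\nabla_aG|\le\frac2{d(x,w_a)}.$$
We insert Eq. (3.1). The constant and $f_a$ contribute nothing, by symmetry about $w_a$. The remainder contributes $O(e^{-cL})$.

For $b\ne a$ we use Newton's theorem. If $r<d(w_a,w_b)$, the mean of $G(x,w_a)$ over the circle $d(x,w_b)=r$ is
$$G(w_b,w_a)+\log\cos^2(r/2R).$$
This follows by placing $w_b$ at the north pole and averaging $\log|z-\omega_a|^2$ over $\arg z$. These circles therefore act as a point charge at $w_b$. The larger circles carry an exponentially small part of $f_b$. Hence
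$$\nabla_a\log Z=-p_a\sum_{b\ne a}q_b\,\nabla_aG(w_a,w_b)+O(e^{-cL}).\tag{3.3}$$

**Charge.** We first use the fact that Eq. (3.3) is a gradient. In a spread configuration, move $w_a$ to $w_a'$ and $w_b$ to $w_b'$ along short disjoint arcs of fixed angular size. Choose them so that
$$\mathcal G=G(w'_a,w'_b)-G(w'_a,w_b)-G(w_a,w'_b)+G(w_a,w_b)\ne0 .$$
This is possible because $\mathcal G$ is the logarithm of the squared modulus of a cross ratio. Integrating Eq. (3.3) in $w_a$, the corresponding double difference of $\log Z$ is $\simeq-p_aq_b\mathcal G$. Integrating in $w_b$, it is $\simeq-p_bq_a\mathcal G$. Thus
$$p_aq_b\simeq p_bq_a.\tag{3.4}$$

Next we use the familiar fact that three vortices make one missing electron [2,16]. For a point $y$ away from the pins, $c_0(y)\Psi_w$ is proportional to the state (2.4) with $N-1$ electrons, the same flux, and an extra pin of strength 3 at $y$. We mark this system by $+$. Everything proved so far applies to it.

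Let $(w,y)$ be spread. Then $\langle n_0(y)\rangle\to1/3$, and Eqs. (A.1) and (A.2) give
$$\langle n_0(x)\rangle^+=\frac{\langle c_0^\dagger(y)n_0(x)c_0(y)\rangle}{\langle n_0(y)\rangle}=\langle n_0(x)\rangle+O\big(e^{-c\,d(x,y)}\big).$$
Taking $x$ at a fixed angular distance from all pins gives $\rho^+_\infty\simeq\rho_\infty$. Integrating over a small cap of fixed angular size about $w_a$ gives $q_a^+\simeq q_a$. Eq. (3.2) for the two systems then gives $q^+_{n+1}\simeq1$.

Eq. (3.4) for the $+$ system now reads $3q_a\simeq p_a$, which is Eq. (2.7). Returning to Eq. (3.2), we find
$$2\pi Q\rho_\infty\simeq N+\frac P3=\frac{Q+3}3 .$$
With Eq. (3.1) this proves (II).

**Partition function.** Put
$$\mathcal E(w)=\log Z+\sum_{a<b}\frac{p_ap_b}3G(w_a,w_b).$$
Eqs. (2.7) and (3.3) give $|\nabla_a\mathcal E|\le Ce^{-cL}$. We set $L_*=9L_1$.

By Appendix B, a separation of at least $3\ell$ can be raised to $6\ell$ along a path of length $C\ell$ on which it stays at least $\ell$. This changes $\mathcal E$ by $O(\ell e^{-c\ell})$. We repeat the step for $\ell=L/3,\,2L/3,\,4L/3,\dots$ until $\ell$ is of order $D$, and then move to a fixed configuration. The errors sum to $O(e^{-cL})$, which proves (IV).

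The gradient bound and Eq. (2.5) also give
$$\frac{\partial}{\partial\omega_a}\log\|\Psi_w\|^2=\frac{2s_a\bar\omega_a}{1+|\omega_a|^2}-\sum_{b\ne a}\frac{p_ap_b/3}{\omega_a-\omega_b}+\frac{\partial\mathcal E}{\partial\omega_a},\tag{3.5}$$
with an exponentially small last term in the sense just stated, and
$$s_a=\frac{Np_a}2+\frac{p_a(P-p_a)}6=\frac{p_aQ}6+\frac{p_a}2-\frac{p_a^2}6.\tag{3.6}$$

**Angular momentum.** We compute the total $S_z=\sum_iz_i\partial_{z_i}-NQ/2$ of a spread configuration in two ways.

The polynomial (2.4) is homogeneous in $(z,\omega)$, of degree $NP+3N(N-1)/2$. Euler's relation and Eq. (3.5) give
$$\langle S_z\rangle=\frac{NP}2-\sum_a\omega_a\frac\partial{\partial\omega_a}\log\|\Psi_w\|^2\simeq\sum_as_a\cos\theta_a .$$
On the other hand, $\cos\theta$ has expectation $(Q-2m)/(Q+2)$ in $e_m$. Hence Eq. (3.1) gives
$$\langle S_z\rangle=-\Big(\frac Q2+1\Big)\int\rho_w\cos\theta\,dA\simeq\sum_a\Big(J_a+\frac Q2q_a\Big)\cos\theta_a .$$
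Changing one $\theta_a$ at a time shows that $J_a\simeq s_a-p_aQ/6$. This is Eq. (2.8), and (III) is proved.

**Statistics.** The vector $\Psi_w$ is holomorphic in the $\omega_a$ and symmetric in pins of equal strength. For the normalized vector $\hat\Psi_w$ the Berry phase is therefore
$$\Theta=i\oint\langle\hat\Psi_w|d\hat\Psi_w\rangle=-{\rm Im}\oint\sum_a\frac{\partial\log\|\Psi_w\|^2}{\partial\omega_a}\,d\omega_a .$$
We insert Eq. (3.5) and use
$$\frac{2\,{\rm Im}(\bar\omega\,d\omega)}{1+|\omega|^2}=(1-\cos\theta)\,d\varphi .$$
The term containing $\mathcal E$ is at most $C|\mathcal C|e^{-cL}$. This gives Eq. (2.10) and completes the proof of the theorem.

The term $p_aQ\Omega_a/6$ is the Aharonov–Bohm phase of a charge $p_a/3$. The term $(p_a/2-p_a^2/6)\Omega_a$ couples the angular momentum to the curvature. The second sum gives $\pi/3$ for a counterclockwise exchange of two elementary vortices.

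**Quasiparticles.** Ref. [1] makes a quasiparticle by shifting the orbitals twice and filling one of the two emptied orbitals; see also Ref. [17]. We use the corresponding many-body state. For a set $I$ of pins with $p_a=2$, and for $j=0$ or $1$, put
$$\Phi_w=\prod_{a\in I}c_j^\dagger(w_a)\,\Psi_w .$$

Let $\chi_a$ be the symmetric orthonormalization of the added orbitals. All the $\chi_a$ are empty in $\Psi_w$. The density of $\Phi_w$ is therefore exactly $\rho_w$ plus the densities of the $\chi_a$, and
$$\langle\hat\Phi_w|d\hat\Phi_w\rangle=\langle\hat\Psi_w|d\hat\Psi_w\rangle+\sum_{a\in I}\langle\chi_a|d\chi_a\rangle .$$
Apart from a phase, the derivative of $e_j^{w_a}$ per unit length is a bounded combination of $e_{j\pm1}^{w_a}$. By Eq. (A.2) we may thus replace $\chi_a$ by $e_j^{w_a}$, with errors of the sizes in Eqs. (2.6) and (2.10).

The orbital $e_j^{w_a}$ carries one electron and angular momentum $j$. Its spin along $w_a$ is $j-Q/2$, so its Berry phase is $(Q/2-j)\Omega_a$. Each quasiparticle is therefore exponentially localized, with
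$$q_a\simeq-\tfrac13,\qquad J_a\simeq\tfrac13+j,\qquad s_a=-\tfrac Q6+\tfrac13+j .$$

A permutation of the added electrons also contributes its sign. The statistical factor for an exchange of two quasiparticles is thus $-e^{4\pi i/3}=e^{i\pi/3}$. For a full circuit of a quasiparticle around an elementary quasihole it is $e^{4\pi i/3}=e^{-2\pi i/3}$.

The angular momentum computed in Ref. [1] is the mechanical one. In the lowest Landau level the mechanical momentum density is $\frac12\hat n\times\nabla\rho$, where $\hat n$ is the normal. For a single vortex at the north pole, integration by parts gives its moment about the axis as
$$-\int\rho\cos\theta\,dA=q+O(1/Q).$$
The limit is $\pm1/3$ for the quasihole and the quasiparticle. Allowing for the opposite orientation, these are the values approached numerically in Ref. [1].

## 4. Summary and Discussion

We have shown that a fixed number of separated, pinned vortices of the ν = 1/3 liquid is a nondegenerate ground state with a size-independent gap. The proof splits flux insertion into two parts. One part acts on finitely many orbitals and is bounded by the Pauli principle. The other changes the interaction by a square-summable error.

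The gap implies exponential screening. Newton's theorem and the removal of one electron then fix the charge, and the angular momentum and statistics follow. In classical language, Eqs. (2.6) and (2.9) prove that the one-component plasma at β = 6 screens these inserted charges.

The results have definite limits. They concern the $V_1$ interaction on the sphere. The constants are not evaluated and depend on the number of vortices, so a finite density of vortices is not covered. The quasiparticle states are explicit trial states and are not claimed to be eigenstates of $H_Q$.

Ref. [1] also reports that the activation energy vanishes at 5.5 T, and suggests that higher Landau levels are responsible. That result concerns the Coulomb interaction with Landau level mixing, and our theorem neither confirms nor excludes it. Appendix A uses the short range of the interaction, and Section 3 uses the exact zero modes. Both steps would need new arguments in the Coulomb case.

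## Appendix A

We derive decay of correlations from (I). The method is that of Lieb and Robinson [18] and of the clustering theorems [19]. Its use for overlapping fermion orbitals goes back to Ref. [20], and a different version for the sphere appears in Ref. [14].

Let $A$ and $B$ be number-conserving products of at most $k$ operators $c_j(x)$, $c_j^\dagger(x)$ with $j\le k$. Suppose that their points lie in sets $X$ and $Y$ at distance $d$. We may take $k\ge P+1$, and constants here may depend on $k$. For $H=H(w)$ and $\tau\ge0$ we claim
$$|T(\tau)|\le Ce^{-c(d+\tau)},\qquad T(\tau)=\langle B\,\Pi^\perp e^{-\tau H}A\rangle .\tag{A.1}$$
At $\tau=0$ this bounds the connected correlation.

Let $\vartheta=d(x,y)/R$. By Wigner's formula for rotation matrices, $\langle e_j^x|e_l^y\rangle$ is a sum of at most $k+1$ terms. Each is bounded by
$$C\big(\sqrt Q\sin\tfrac\vartheta2\big)^b\cos^{Q-b}\tfrac\vartheta2,\qquad0\le b\le2k .$$
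Since $\cos\frac\vartheta2\le e^{-\vartheta^2/8}$, we have for $Q\ge4k$
$$|\langle e_j^x|e_l^y\rangle|\le C\big(1+d(x,y)\big)^{2k}e^{-d(x,y)^2/8}\le Ce^{-2d(x,y)}.\tag{A.2}$$

By Eqs. (2.1) and (2.3), $H=\int d\lambda(y)\,h(y)$, where each $h(y)$ is a product of at most four fermion operators at $y$. The measure $\lambda$ is a bounded multiple of area plus $P$ unit point masses. Hence $\int e^{-d(x,y)}d\lambda(y)\le C$.

Let $u(x,t)$ be the largest norm of $[e^{iHt}ae^{-iHt},A]$, where $a$ runs over $c_j(x)$ and $c_j^\dagger(x)$ with $j\le k$. The commutator $[h(y),a]$ is a sum of overlaps (A.2) times products of at most three operators at $y$. The equation of motion and the Leibniz rule give
$$u(x,t)\le Ce^{-d(x,X)}+C\left|\int_0^tds\int d\lambda(y)\,e^{-2d(x,y)}u(y,s)\right| .$$
Gronwall's inequality for $\sup_xe^{d(x,X)}u(x,t)$ yields $u(x,t)\le Ce^{v|t|-d(x,X)}$ with a constant $v$. Therefore
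$$\phi(t)\equiv\langle[e^{iHt}Be^{-iHt},A]\rangle,\qquad|\phi(t)|\le\min\big(2,\;Ce^{v|t|-d}\big).\tag{A.3}$$

The gap gives $|T(\tau)|\le e^{-\gamma\tau}$. It therefore suffices to prove $|T(\tau)|\le Ce^{-cd}$ for large $d$ and $\tau\le\gamma d/2$. For $\tau>0$ define
$$\zeta(E)=\frac i{2\pi}\int dt\,\frac{e^{-t^2/d-iEt}}{t+i\tau}=\sqrt{\frac d{4\pi}}\int_0^\infty dE'\,e^{-\tau E'-(E-E')^2d/4}.$$
For $E\ge\gamma$, the second form shows that both $|\zeta(E)-e^{\tau^2/d-\tau E}|$ and $|\zeta(-E)|$ are at most $e^{-\gamma^2d/4}$. The ground state contributions cancel in $\phi$. The spectral decomposition then gives
$$\Big|e^{\tau^2/d}\,T(\tau)-\frac i{2\pi}\int dt\,\frac{e^{-t^2/d}\phi(t)}{t+i\tau}\Big|\le2e^{-\gamma^2d/4}.$$

Suppose first that $\tau\ge e^{-d/4}$. By Eq. (A.3), the region $|t|\le d/2v$ contributes at most $Cde^{-d/4}$ to the integral, and the rest contributes at most $Ce^{-d/4v^2}$. For smaller $\tau$ we use $|dT/d\tau|\le\|[H,A]\|\le C$. This proves Eq. (A.1).

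## Appendix B

We construct the paths used in Section 3. Two elementary facts are needed.

(a) There is a constant $C_0(n)\ge6$ with the following property. If $\ell\le\ell_*\equiv D/C_0$, every disc of radius $C_0\ell$ contains a point at distance at least $6\ell$ from any $3n$ given points. This follows by comparing areas, since a disc of radius $r\le D$ has area between $4r^2/\pi$ and $\pi r^2$.

(b) Suppose that the pins are at least $3\ell$ apart. Let one pin move, along at most two geodesic segments, to a target at least $3\ell$ from the others. Whenever the route enters the disc of radius $\ell$ about another pin, replace the part between the first entry and the last exit by an arc of the boundary. The separation then stays at least $\ell$. The added arcs have total length at most $2\pi n\ell$ and lie within $2\ell$ of the original route.

To obtain (M), take $\ell=L_1$. By (a), choose targets within $C_0L_1$ of the antipode of $x$, separated from each other and from all points of $w$ and $w'$. Move the pins whose positions differ, one at a time, radially away from $x$ to the antipode and then to their targets, with the detours (b). Starting from $w$ or from $w'$, we reach the same configuration. Along each path
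$$\int e^{-c\,d(x,w_a(s))}\,ds\le Ce^{-cr},$$
which proves (M).

To raise a separation from $3\ell$ to $6\ell$ when $\ell\le\ell_*$, choose by (a) a target within $C_0\ell$ of each pin. Take the targets at least $6\ell$ from each other and from the old positions. Moving the pins one at a time by (b) requires a total length of at most $C\ell$.

Finally, two configurations with separation at least $3\ell_*$ can be joined in the same way through a common set of targets. The length of this path is at most $CD$, and the separation along it is at least $\ell_*$.
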